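\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setting}[equation]{Setting}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
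\newcommand{\sV}{\mathsf{V}}
\newcommand{\FN}{\mathsf{FN}}
\newcommand{\Prb}{\mathsf{Pr}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Db}{\sD^{\mathrm b}}
\newcommand{\DFN}{\sD^{\mathrm b}_{\mathrm{FN}}}
\newcommand{\DHo}{\sD^{\mathrm b}_{\rH}}
\newcommand{\DXS}{\cD_{X\times S/S}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\Rhom}{R\mathcal{H}om}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Riemann-Hilbert correspondence without regularity or holonomicity]
{Relative Riemann-Hilbert correspondence\\ without regularity or holonomicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

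\subjclass[2020]{32C38, 14F10, 35A27, 46M18}
\keywords{Relative $\mathcal D$-module, Riemann-Hilbert correspondence, irregular singularity, nuclear Fr\'echet module, H\"older sheaf}

\begin{abstract}
We prove that the bounded derived category of nuclear Fr\'echet $\cD$-modules on a complex manifold $X$, over an arbitrary nuclear Fr\'echet algebra of parameters, is equivalent to a category of sheaves whose definition uses only the metric space $X$ up to H\"older homeomorphism. Differential operators have finite order, and neither regularity nor holonomicity is assumed. It follows that this category of $\cD$-modules is a topological invariant of $X$ when $\dim X\neq2$. We also obtain a fully faithful solution functor on all coherent relative $\cD$-modules, irregular families included.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the topological description of linear differential systems which depend on parameters. Let $X$ and $S$ be complex manifolds, let $p:X\times S\to S$ be the projection, and let $\DXS$ be the sheaf of relative differential operators. Fiorot, Monteiro Fernandes and Sabbah \cite[Th.\,2]{FMS} proved that the solution functor is an anti-equivalence between regular holonomic complexes of $\DXS$-modules and $\C$-constructible complexes of $p^{-1}\cO_S$-modules. This extends the theorem of Kashiwara \cite{Ka} and Mebkhout \cite{Me}. Many simple families lie outside this correspondence. The following three have the form $\cM=\DXS/\DXS P$, with $X=S=\C$ and coordinates $(z,s)$.

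\begin{enumerate}
\item\label{ex:1}
For $P=z^2\partial_z+s$, the module is relative holonomic. Its solution $e^{s/z}$ has an irregular singularity which disappears at $s=0$.
\item\label{ex:2}
For $P=z-s$, every member of the family is regular holonomic, but the singular point moves.
\item\label{ex:3}
For $P=z^3\partial_z^2+sz\partial_z-1$, the module is relative holonomic. On the regular holonomic module $\cN=\cO_{X\times S}[1/z]/\cO_{X\times S}$ we have
\[
Pz^{-k}=-(sk+1)z^{-k}+k(k+1)z^{-k+1}.
\]
Hence $\mathcal{E}xt^1(\cM,\cN)$ has an exhaustive filtration with graded pieces $\cO_S/(sk+1)$, $k\geq1$. Its nonzero stalks form a non-closed set, so it is not $\cO_S$-coherent.
\end{enumerate}

By \eqref{ex:3}, a correspondence which includes irregular families has to give up the finiteness properties of constructible complexes. We give them up on both sides, and what we obtain is an equivalence of categories.

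On the side of differential equations, we consider all $\cD$-modules whose spaces of sections are nuclear Fr\'echet (FN) spaces. The parameters are given by an FN algebra $A$, not necessarily commutative. For instance, $A$ can be $\cO(S)$ for a Stein space $S$ (possibly singular and non-reduced), or $\C\lb\hbar\rb$, or the algebra of $C^\infty$ functions on a manifold. The resulting category is denoted by $\DFN(\cD_X;A)$ (Definition \ref{def:DFN}).

On the side of sheaves, we start from the fact that a sheaf on $X$ is determined by its pullbacks to the profinite sets mapping to $X$, and that a sheaf of vector spaces on a profinite set is a module over the ring of locally constant functions. We use a metric version of this description. A \emph{probe} is a countable disjoint union $K$ of compact ultrametric spaces of finite box dimension. We denote by $\cC(K)$ the algebra of functions $u:K\to\C$ which are \emph{constant to infinite order}, in the sense that, on each compact piece,
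\begin{equation}\label{eq:CK}
|u(k)-u(k')|\leq C_N\dist(k,k')^N\qquad\text{for every }N.
\end{equation}
A \emph{H\"older sheaf} on $X$ attaches to each probe $K$ and each locally H\"older map $K\to X$ a bounded complex of FN modules over $\cC(K)\hot A$, compatibly with base change (Definition \ref{def:Holder}). Neither the complex structure nor the differentiable structure of $X$ enters this definition, except through the class of H\"older maps. We write $\DHo(X;A)$ for the category of H\"older sheaves.

\begin{theoremintro}[Riemann-Hilbert correspondence]\label{th:RH}
For every complex manifold $X$ and every FN algebra $A$, there is an equivalence of stable $\infty$-categories
\[
\DR^\rH:\DFN(\cD_X;A)\overset\sim\longrightarrow\DHo(X;A).
\]
It commutes with restriction to open subsets, and it is symmetric monoidal if $A=\C$.
\end{theoremintro}

The functor and its quasi-inverse are given explicitly by \eqref{eq:DRH}. For bundles with flat connection, it is classical that the category only depends on the topology of $X$. This now extends to all FN modules.

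\begin{theoremintro}[Topological invariance]\label{th:top}
Every locally bi-H\"older homeomorphism $X\to Y$ between complex manifolds induces an equivalence $\DFN(\cD_X;A)\simeq\DFN(\cD_Y;A)$, which is symmetric monoidal if $A=\C$. In particular, such an equivalence exists whenever $X$ and $Y$ are homeomorphic and of complex dimension different from $2$.
\end{theoremintro}

Coherent modules enter through duality. Taking $A=\cO(V)$ for $V$ open in $S$, and localizing on $X\times S$, we get a category $\sD_\rH(X\times S/S)$ of relative H\"older sheaves. It contains a constant object $\cC_S$, which plays the role of $p^{-1}\cO_S$, and an object $\cO^\rH_{X\times S}$ on which $\DXS$ acts.

\begin{theoremintro}[Relative correspondence for coherent modules]\label{th:rel}
For all complex manifolds $X$ and $S$, the functor
\[
\Sol^\rH=\Rhom_{\DXS}(\,\cdot\,,\cO^\rH_{X\times S}):\Db_{\mathrm{coh}}(\DXS)^{\mathrm{op}}\longrightarrow\sD_\rH(X\times S/S)
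\]
is fully faithful. Moreover, there are functorial isomorphisms
\[
\cM\simeq\Rhom(\Sol^\rH\cM,\cO^\rH_{X\times S}),\qquad
\Rhom_{\DXS}(\cM,\cO_{X\times S})\simeq\Rhom(\cC_S,\Sol^\rH\cM).
\]
\end{theoremintro}

This applies to the three examples above. The last isomorphism says that the solution complex used in \cite{FMS} is, up to a shift, the ordinary sheaf underlying $\Sol^\rH\cM$. We do not give an intrinsic characterization of the H\"older sheaves which come from holonomic modules, and we do not recover the finiteness theorems of the regular theory.

The proof rests on an elementary fact. The union of the spaces of bounded holomorphic functions on the discs $|z|<4^{-n}$ is the ring of convergent series. If one also allows sums $\sum u_n$, where $u_n$ lives on the $n$-th disc and its norm decreases faster than any exponential, one gets exactly $\C\lb z\rb$. Thus the formal neighbourhood of a point, which governs operators of finite order, can be described in metric terms. Performing this construction along a map $f:K\to X$ gives an algebra $\cO(f)$ with a flat connection, whose constants are $\cC(K)$. We show that every FN $\cD$-module has enough horizontal sections over $\cO(f)$. We then construct one probe $\pi:T\to X$ along which $\cD$-modules descend.

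\subsubsection*{Comparison with other works on the Riemann-Hilbert correspondence}
\begin{enumerate}
\item
When $S$ is a point, D'Agnolo and Kashiwara \cite{DK} embed holonomic complexes fully faithfully into $\R$-constructible enhanced ind-sheaves. Their proof uses the normal forms of Kedlaya and Mochizuki, and their functor is not essentially surjective. The relative theory of \cite{FMS}, recently continued in \cite{MF}, concerns regular modules. We use neither normal forms nor resolution of singularities.
\item
The closest results are those for operators of infinite order. Prosmans and Schneiders \cite{PS} reconstruct a perfect complex of $\cD_X^\infty$-modules from its solutions, regarded as a sheaf of ind-Banach spaces. Scholze \cite{Sch} identifies the analytic de Rham stack of $X$ (cf.\ \cite{RC}) with its Betti stack, which is built from locally constant functions on profinite sets. Our definition of H\"older sheaves and our use of descent are modelled on this theorem. However, extension of scalars to $\cD^\infty_X$ identifies each holonomic module with a regular one \cite{KK}. Replacing locally constant functions by \eqref{eq:CK} is what retains the irregular information. Fully faithful functors beyond the holonomic case also exist in the $p$-adic setting \cite{Wi}.
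\item
Fr\'echet $\cO$-modules and their localization go back to Taylor \cite{Ta} and to Ramis and Ruget \cite{RR}; see also \cite{BK}. Complexes of FN $\cD$-modules are attached to $\R$-constructible sheaves by the Whitney functor of Kashiwara and Schapira \cite{KS}. The probe $\pi$ is the classical redundant binary expansion of real numbers, and the averaging operator of Lemma \ref{lem:average} is a smooth variant of the one in Milyutin's lemma (cf.\ \cite{Pe}).
\end{enumerate}

\subsubsection*{Organization of the paper}
Section \ref{sec:review} fixes the homological framework and recalls Mathew's descent theorem. In Section \ref{sec:probes} we define the algebras $\cO(f)$ and establish the exact sequences which they satisfy. Section \ref{sec:dyadic} is devoted to the probe $\pi$. Theorems \ref{th:RH} and \ref{th:top} are proved in Section \ref{sec:proof}, and Theorem \ref{th:rel} in Section \ref{sec:rel}, which ends with two examples.

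\section{A review on Fr\'echet \texorpdfstring{$\cD$}{D}-modules and descent}\label{sec:review}

Manifolds are second countable, and $X$ has pure dimension $d\geq1$. On $\C^d$ we use the norm $|z|=\max|z_i|$. Derived categories are stable $\infty$-categories, and their limits are taken in that sense \cite{HTT,HA}. A \emph{thick} subcategory is a full subcategory closed under shifts, cones and direct summands.

\subsection{Nuclear Fr\'echet spaces}\label{subsec:FN}
We refer to \cite{Pi,Tr} for nuclear spaces. The category $\FN$ of complex FN spaces is essentially small. It is an exact category, a sequence being exact if it is so as a sequence of vector spaces. The completed tensor product $\hot$ is exact, and commutes with kernels and countable products. FN algebras are unital and associative, and all multiplications and actions are continuous.

Let $\sV$ be the Gabriel-Quillen envelope of $\FN$, that is, the Grothendieck abelian category of left exact functors on $\FN^{\mathrm{op}}$. We use the following standard properties (for the first two, cf.\ \cite[App.\,A]{TT} and \cite[\S12]{Ke}).

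\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item\label{Va}
$\FN$ is a full subcategory of generators of $\sV$, and $\C$ is projective. A bounded complex of FN spaces is exact in $\sV$ if and only if it is exact as a complex of vector spaces.
\item\label{Vb}
The functor $\Db(\FN)\to\sD(\sV)$ is fully faithful. Hence, for FN spaces $W,E$ and $i\geq1$, each class in $\Ext^i_{\sV}(W,E)$ is killed by a closed embedding of $E$ into an FN space. As countable products are exact in $\FN$, they commute with $\Ext^i_\sV(W,\cdot)$, so they are also products in $\sD(\sV)$.
\item\label{Vc}
The product $\hot$ extends to $\sV$ by colimits. Every FN space $W$ is flat, because $W\hot(\cdot)$ preserves kernels and surjections in $\FN$. Thus $\sD(\sV)$ is a presentably symmetric monoidal stable $\infty$-category.
\end{enumerate}

For an algebra $R$ in $\sV$, we denote by $\sD(R)$ the derived category of $R$-modules in $\sV$, and by $\DFN(R)$ the thick subcategory generated by the $R$-modules which are FN spaces. We fix an FN algebra $A$.

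\subsection{Fr\'echet \texorpdfstring{$\cD$}{D}-modules}
A \emph{chart} is an open subset $U\subset X$ isomorphic to a Stein open subset of $\C^d$, not necessarily connected. The intersection of two charts is a chart. Moreover, $X$ is a finite union of charts. Indeed, a Vitali argument gives a covering by small coordinate balls, each of which meets at most $N$ others. These can be sorted into $N+1$ families of disjoint balls.

Let $U$ be a chart with coordinates $z$. By Cartan's Theorem B, the Koszul complex of the functions $z_i-z'_i$ on $\cO(U\times U)$ is a resolution of $\cO(U)$. The augmented complex is bounded and consists of flat $\cO(U)$-modules. Therefore every FN $\cO(U)$-module $N$ has a functorial resolution
\begin{equation}\label{eq:Koszul}
0\to\cO(U)\hot N\otimes\Lambda^d\to\cdots\to\cO(U)\hot N\to N\to0,
\qquad\Lambda^i:=\textstyle\bigwedge^i\C^d.
\end{equation}
In the same way, for FN modules $N_0,\dots,N_q$, the product $N_0\otimes^L_{\cO(U)}\cdots\otimes^L_{\cO(U)}N_q$ is the Koszul complex of the differences $z^{(j)}_i-z^{(0)}_i$ acting on $N_0\hot\cdots\hot N_q$.

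We regard $\cD(U)=\bigoplus_\alpha\cO(U)\partial^\alpha$ as an algebra in $\sV$, and we set
\[
\sM(U;A)=\sD(\cD(U)\hot A),\qquad\sM(U)=\sM(U;\C).
\]
The category $\sM(U)$ is presentably symmetric monoidal for $\otimes^L_{\cO(U)}$, and $\sM(U;A)$ is the category of $A$-modules in it. An FN $\cD(U)$-module is just an FN $\cO(U)$-module with a continuous flat connection.

For an FN module $N$ over $\cO(U)\hot A$, let $J(N)=N\lb t_1,\dots,t_d\rb$, on which $a\in\cO(U)$ acts by the Taylor series $a(z+t)$ and $\partial_i$ acts by $\partial_{t_i}$. This is an FN module over $\cD(U)\hot A$, and the functor $J$ is exact.

Let $\cP(U)=\cO(U)\lb t\rb$ be the formal completion of $\cO(U\times U)$ along the diagonal, where $(z,w)$ are the coordinates of $U\times U$ and $t=w-z$. It carries two commuting actions of $\cD(U)$:
\begin{itemize}
\item the \emph{$z$-action}, by $a(z)$ and $\partial_{z_i}-\partial_{t_i}$;
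\item the \emph{$w$-action}, by $a(z+t)$ and $\partial_{t_i}$.
\end{itemize}
We view $\cP(U)$ as an object of $\sM(U)$ through the $z$-action. Exchanging $z$ and $w$ gives an isomorphism $\cP(U)\simeq J(\cO(U))$.

\begin{lemma}\label{lem:jets}\mbox{}
\begin{enumerate}
\item\label{jets1}
If $M$ is an FN module over $\cD(U)\hot A$, the map $m\mapsto\sum_\alpha(\partial^\alpha m)t^\alpha/\alpha!$ is a quasi-isomorphism from $M$ to the Koszul complex of the operators $\partial_i-\partial_{t_i}$ on $J(M)$, where $\partial_i$ acts on the coefficients.
\item\label{jets2}
The thick subcategory $\DFN(\cD(U)\hot A)$ is generated by the modules $\cP(U)\hot W$, where $W$ is an FN $A$-module.
\item\label{jets3}
For $M\in\sM(U;A)$ and an FN module $N$ over $\cO(U)\hot A$, evaluation at $t=0$ induces an isomorphism
\[
\RHom_{\cD(U)\hot A}(M,J(N))\simeq\RHom_{\cO(U)\hot A}(M,N).
\]
\end{enumerate}
\end{lemma}

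\begin{proof}
The maps in \eqref{jets1} are $\cD(U)$-linear by the Leibniz rule. Conjugation by $\exp(\sum t_i\partial_i)$ turns the Koszul complex into the formal de Rham complex in $t$, which is a resolution of $M$. For \eqref{jets2}, combine \eqref{jets1} with \eqref{eq:Koszul} and note that $J(\cO(U)\hot W)\simeq\cP(U)\hot W$. Finally, the right adjoint of the forgetful functor $\sM(U;A)\to\sD(\cO(U)\hot A)$ sends $N$ to the product $\prod_\alpha N$ in $\sD(\sV)$. By \ref{subsec:FN}\eqref{Vb} this product is $J(N)$, whence \eqref{jets3}.
\end{proof}

For charts $U'\subset U$, the functor $\cO(U')\otimes^L_{\cO(U)}(\cdot)$ sends $\cP(U)\hot W=\cO(U)\hot\C\lb t\rb\hot W$ to $\cP(U')\hot W$. It thus preserves $\DFN$.

\begin{definition}\label{def:DFN}
We set $\DFN(\cD_X;A)=\lim_U\DFN(\cD(U)\hot A)$, where $U$ runs over the charts of $X$.
\end{definition}

If $X$ is a Stein open subset of $\C^d$, this is simply $\DFN(\cD(X)\hot A)$.

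\subsection{Descent}
Let $(\mathsf C,\otimes,\one)$ be a presentably symmetric monoidal stable $\infty$-category. A commutative algebra $R$ in $\mathsf C$ is \emph{descendable} if $\one$ belongs to the thick tensor ideal generated by $R$. In that case, by a theorem of Mathew \cite[Prop.\,3.22]{Ma}, extension of scalars is an equivalence
\begin{equation}\label{eq:Mathew}
\mathsf C\overset\sim\longrightarrow\lim_{[q]\in\Delta}\Mod_{R^{\otimes(q+1)}}(\mathsf C).
\end{equation}
We will apply it through the following variant of a well-known criterion.

\begin{lemma}\label{lem:criterion}
Let $R$ and $R'$ be commutative algebras in $\mathsf C$. Assume that there is a morphism $R\to R'$ in $\mathsf C$ which is compatible with the units (but not necessarily multiplicative), and that $\one$ is a finite iterated extension of shifts of $R'$. Then $\one$ belongs to the thick subcategory generated by the objects $R^{\otimes j}$, $j\geq1$. In particular, $R$ is descendable.
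\end{lemma}

\begin{proof}
Let $u:I\to\one$ be the fibre of $\one\to R$. The composition $R'\to R\otimes R'\to R'\otimes R'\to R'$ is the identity, so $u\otimes R'=0$. If $N$ is an extension of $N'$ and $N''$, with $u^{\otimes a}\otimes N'=0$ and $u^{\otimes b}\otimes N''=0$, then $u^{\otimes(a+b)}\otimes N=0$. Hence $u^{\otimes m}=0$ for some $m$, and $\one$ is a direct summand of the cone of $u^{\otimes m}$. This cone is an iterated extension of the objects $I^{\otimes j}\otimes R$, $0\leq j<m$, which belong to the required subcategory.
\end{proof}

\section{Holomorphic functions along a probe}\label{sec:probes}

\subsection{The algebras \texorpdfstring{$\cO(f)$}{O(f)}}
A \emph{compact probe} is a compact ultrametric space $K$ such that the set $K_n$ of its closed balls of radius $2^{-n}$ has cardinality $O(C^n)$ for some $C$. Recall that $K_n$ is a partition of $K$, and that points of distinct balls are at distance $>2^{-n}$. A \emph{probe} is a countable disjoint union of compact probes. Closed subsets and finite products of probes (with the maximum metric) are probes. From now on, \emph{H\"older} means locally H\"older with some positive exponent, a manifold being given any Riemannian distance.

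A sequence of numbers is \emph{rapid} if it is $O(2^{-Nn})$ for every $N$. A sequence in a Fr\'echet space is rapid if it is so for each continuous seminorm. The space $\mathfrak s$ of rapid complex sequences is an FN space, and for an FN space $W$, the space of rapid sequences in $W$ is $W\hot\mathfrak s$.

\begin{definition}\label{def:Of}
Let $K$ be a compact probe and let $f:K\to\C^d$ be H\"older. We denote by $\cO(f)$ the set of families $\varphi=(\varphi_k)\in\prod_{k\in K}\widehat\cO_{f(k)}$ of formal power series which have an expansion
\[
\varphi=\sum_{n\geq1}\ \sum_{b\in K_{cn}}\one_b\,u_{n,b}
\]
for some integer $c\geq1$, where $u_{n,b}$ is holomorphic on the $2^{-cn}$-neighbourhood of $f(b)$ and the sequence $\max_b\sup|u_{n,b}|$ is rapid. For an arbitrary probe, $\cO(f)$ is the product of these spaces over the compact pieces.
\end{definition}

Here $\one_b$ is the characteristic function of $b$. Each Taylor coefficient of the series converges, by Cauchy's inequalities. In such an expansion, $c$ can be increased at will. It follows that, if $\kappa:K'\to K$ is H\"older and $g$ is a holomorphic map defined near $f(K)$, composition defines a map $\cO(g\circ f)\to\cO(f\circ\kappa)$. In particular, for $f$ with values in a chart, $\cO(f)$ does not depend on the coordinates.

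All statements of this section pass to countable products, so \emph{in the proofs we assume that the probes are compact}. We will work with a fixed system of polydiscs.

\begin{setting}\label{set:E}
Put $r_n=4^{-n}$. Choose $c$ so large that $\diam f(b)\leq r_n/2$ for all $n\geq1$ and all $b\in B_n:=K_{cn}$. The sets $B_n$ are regarded as disjoint. For $b\in B_n$, choose $k_b\in b$, and let $P_b$ be the open polydisc with centre $f(k_b)$ and radius $r_n$. It contains the $r_n/2$-neighbourhood of $f(b)$. If $b'\in B_{n+1}$ and $b'\subset b$, then $P_{b'}$ lies in the polydisc with centre $f(k_b)$ and radius $\frac34r_n$.

Let $E_n=\prod_{b\in B_n}H^\infty(P_b)$ be the Banach space of bounded holomorphic functions on these polydiscs, with the supremum norm, and let $\sigma:E_n\to E_{n+1}$ be the restriction. For this or any other sequence of Banach spaces linked by contractions $\sigma$, we denote by $\mathfrak s(E)$ the Fr\'echet space of sequences $e=(e_n)_{n\geq1}$, $e_n\in E_n$, such that
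\[
\|e\|_N:=\sum_n2^{Nn}\|e_n\|<\infty\qquad\text{for all }N.
\]
The map $\sigma$ acts on $\mathfrak s(E)$ as a shift, and $1-\sigma$ is injective.
\end{setting}

\begin{proposition}\label{prop:presentation}
Summation gives an exact sequence
\[
0\to\mathfrak s(E)\xrightarrow{\ 1-\sigma\ }\mathfrak s(E)\longrightarrow\cO(f)\to0.
\]
\end{proposition}

\begin{proof}
The sum of an element of $\mathfrak s(E)$ belongs to $\cO(f)$, since $P_b$ contains the $r_n/2$-neighbourhood of $f(b)$. Conversely, given an expansion as in Definition \ref{def:Of} with constant $c'$, its $n$-th term restricts to an element of $E_{c'n}$. This proves surjectivity.

Summation clearly vanishes on the image of $1-\sigma$. Let $e\in\mathfrak s(E)$ have sum zero, and set $g_n=\sum_{m\leq n}\sigma^{n-m}e_m\in E_n$. We have to show that $\|g_n\|$ is rapid, for then $e=(1-\sigma)g$. Fix $N$ and $b\in B_n$. We still write $e_m$ for the component of $e_m$ at the ball containing $k_b$. It is holomorphic on the polydisc with centre $f(k_b)$ and radius $r_m/2$. Let $\mathrm Te_m$ be its Taylor polynomial of degree $<N$ at $f(k_b)$. Cauchy's inequalities give, on $P_b$,
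\[
|e_m-\mathrm Te_m|\leq C_N4^{(m-n)N}\|e_m\|\quad(m\leq n),\qquad
|\mathrm Te_m|\leq C_N4^{(m-n)N}\|e_m\|\quad(m>n),
\]
where $C_N$ only depends on $N$ and $d$. By assumption $\sum_m\mathrm Te_m=0$. Hence, on $P_b$,
\[
g_n=\sum_{m\leq n}(e_m-\mathrm Te_m)-\sum_{m>n}\mathrm Te_m,
\]
and therefore $\|g_n\|\leq C_N4^{-nN}\|e\|_{2N}$.
\end{proof}

Summation is continuous with values in $\prod_k\widehat\cO_{f(k)}$, so its kernel is closed, and the quotient seminorms $\|\cdot\|_N$ make $\cO(f)$ a Fr\'echet space. By the closed graph theorem, this topology does not depend on the choices, and the composition maps above are continuous.

\begin{proposition}[First properties of $\cO(f)$]\label{prop:first}
Let $f:K\to U\subset\C^d$ and $g:L\to\C^{d'}$ be H\"older maps defined on probes, with $U$ open.
\begin{enumerate}
\item\label{first1}
$\cO(f)$ is a commutative FN algebra over $\cO(U)$, on which the $\partial_i$ act as continuous derivations.
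\item\label{first2}
If $d=0$, then $\cO(f)=\cC(K)$. If $K$ is a point, then $\cO(f)=\widehat\cO_{f(K)}$.
\item\label{first3}
The natural map $\cO(f)\hot\cO(g)\to\cO(f\times g)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{first1} To multiply two expansions, we regard $e_ne'_m$ as an element of $E_{\max(n,m)}$. The derivation $\partial_i$ maps $E_n$ to $E_{n+1}$ with norm at most $4/r_n$. An element of $\cO(U)$ has an expansion with a single term. It remains to prove nuclearity. For $b\in B_n$ and $\alpha\in\N^d$, set
\[
\epsilon_{b,\alpha}=\one_b\cdot\bigl((z-f(k_b))/r_n\bigr)^\alpha.
\]
Regarding it as an element of $E_{n+1}$, we get
\begin{equation}\label{eq:eps}
\|\epsilon_{b,\alpha}\|_N\leq2^{N(n+1)}(3/4)^{|\alpha|}.
\end{equation}
Consider the K\"othe space of families $(a_{b,\alpha})$ of complex numbers such that
\begin{equation}\label{eq:Kothe}
\sum_n\sum_{b\in B_n}\sum_\alpha|a_{b,\alpha}|\,2^{Nn}\theta^{|\alpha|}<\infty
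\qquad\text{for all $N$ and all }\theta\in(0,1).
\end{equation}
Since $\#B_n$ grows at most exponentially, this space is nuclear by the Grothendieck-Pietsch criterion. By \eqref{eq:eps}, the formula $a\mapsto\sum a_{b,\alpha}\epsilon_{b,\alpha}$ defines a continuous map from it to $\cO(f)$. This map is onto, since the Taylor expansion of $e\in\mathfrak s(E)$ has coefficients $|a_{b,\alpha}|\leq\|e_n\|$. Hence $\cO(f)$ is nuclear.

\eqref{first2} Let $d=0$. If $u=\sum e_n$ and $\dist(k,k')\leq2^{-cn}$, then $|u(k)-u(k')|\leq2\sum_{m>n}\|e_m\|$, so $u$ satisfies \eqref{eq:CK}. Conversely, if $u$ satisfies \eqref{eq:CK}, the functions $u_n=\sum_{b\in B_n}u(k_b)\one_b$ converge to $u$, and $\sup|u_{n+1}-u_n|$ is rapid.

Let now $K$ be a point mapping to $0$, and let $\sum v_j$ be a formal series, with $v_j$ homogeneous of degree $j$. Choose a strictly increasing sequence $(n_j)$ such that $|v_j|\leq2^{n_j}$ on the unit polydisc. The norm of $v_j$ in $E_{n_j}$ is at most $2^{(1-2j)n_j}$. Thus the $v_j$ form an element of $\mathfrak s(E)$.

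\eqref{first3} Taylor coefficients separate the points of $\cO(f)$ and of $\cO(g)$. By nuclearity, their tensor products separate the points of $\cO(f)\hot\cO(g)$, so the map is injective. We can use for $f\times g$ the products of the balls and polydiscs chosen for $f$ and $g$, with a common constant $c$. Then each element of $\cO(f\times g)$ is the sum of a series $\sum a_{b,b',\alpha,\alpha'}\,\epsilon_{b,\alpha}\otimes\epsilon_{b',\alpha'}$ whose coefficients satisfy \eqref{eq:Kothe}. By \eqref{eq:eps}, this series converges absolutely in $\cO(f)\hot\cO(g)$. The map is therefore bijective, hence an isomorphism.
\end{proof}

\subsection{The de Rham and Koszul complexes}
The next lemma reduces exactness for the spaces $\cO(f)$ to estimates on polydiscs.

\begin{lemma}\label{lem:exact}
Let $(E_n^\bullet)_{n\geq1}$ be complexes of Banach spaces with differentials of norm at most $C^n$, linked by morphisms of complexes $\sigma$ of norm at most $1$. Assume that there is an integer $a\geq2$ such that the image in $E^\bullet_{an}$ of every cocycle $e\in E_n^\bullet$ is the coboundary of an element of norm at most $C^n\|e\|$. Then the complex $\mathfrak s(E^\bullet)/(1-\sigma)\mathfrak s(E^\bullet)$ is exact.
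\end{lemma}

\begin{proof}
For $e\in E^\bullet_n$, set $\tau e=\sigma^{(a-1)n}e$ and $\rho e=\sum_{0\leq j<(a-1)n}\sigma^je$. For $e\in\mathfrak s(E^\bullet)$, the $m$-th components of $\tau e$ and $\rho e$ have norm at most $\sum_{n\geq m/a}\|e_n\|$. Thus $\tau$ and $\rho$ are endomorphisms of the complex $\mathfrak s(E^\bullet)$. By assumption, $\tau$ is zero on cohomology. The identities
\[
(1-\sigma)\rho=1-\tau,\qquad\rho(1-\sigma)=1-(1+\sigma+\dots+\sigma^{a-1})\tau
\]
show that the injective map $1-\sigma$ is a quasi-isomorphism.
\end{proof}

\begin{proposition}[Poincar\'e lemma]\label{prop:Poincare}
For every H\"older map $f:K\to\C^d$, the de Rham complex
\[
0\to\cC(K)\to\cO(f)\to\cO(f)\otimes\Lambda^1\to\cdots\to\cO(f)\otimes\Lambda^d\to0
\]
is exact.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:exact} with $a=2$, $E_n^{-1}=\C^{B_n}$ and $E_n^i=E_{n+i}\otimes\Lambda^i$ for $i\geq0$. In degrees $\geq0$, the differential is the exterior derivative followed by restriction. A shift of indices does not change the cokernel of $1-\sigma$, so the quotient complex is the one in the statement.

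By analytic continuation, a cocycle $e\in E_n^i$ with $i\geq0$ is a closed form on each $P_b$, $b\in B_{n+i}$. If $i=0$, it is constant on each $P_b$. If $i\geq1$, radial integration gives a primitive of norm $O(\|e\|)$ in $E_{n+i}\otimes\Lambda^{i-1}=E^{i-1}_{n+1}$, whose coboundary is $\sigma e$.
\end{proof}

\begin{proposition}[Restriction to a subspace]\label{prop:Koszul}
Let $h=(h',h''):L\to\C^{d'}\times\C^{d''}$ be a H\"older map defined on a probe, and let $L_0=\{h''=0\}$. Assume that, on each compact piece of $L$, there are $C,\beta>0$ such that
\begin{equation}\label{eq:Loj}
\min\bigl(1,\dist(\ell,L_0)\bigr)\leq C|h''(\ell)|^\beta.
\end{equation}
Then the Koszul complex of the coordinates $z''$ on $\cO(h)$ is a resolution of $\cO(h'|_{L_0})$.
\end{proposition}

\begin{proof}
In Setting \ref{set:E}, choose $k_b\in L_0$ whenever $b$ meets $L_0$. The balls of $L_0$ are the non-empty traces of those of $L$. Hence the spaces
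\[
F_n=\prod_{b\in B_n,\ b\cap L_0\neq\varnothing}H^\infty(P_b\cap\{z''=0\})
\]
present $\cO(h'|_{L_0})$ as in Proposition \ref{prop:presentation}. We apply Lemma \ref{lem:exact} to the Koszul complexes of $z''$ on $E_n$, augmented by $E_n\to F_n$. Each of them is a product indexed by $b\in B_n$, and we treat the factors separately.

If $b$ meets $L_0$, the centre of $P_b$ lies on $\{z''=0\}$. The operators $u\mapsto(u-u|_{z''_i=0})/z''_i$ have norm at most $2/r_n$ on $H^\infty(P_b)$, and they provide a contracting homotopy of norm $O(4^n)$.

If $b$ does not meet $L_0$, then $\dist(\ell,L_0)>2^{-cn}$ for $\ell\in b$. By \eqref{eq:Loj}, we have $|h''|\geq C_1^{-n}$ on $b$, with $C_1$ independent of $n$ and $b$. Choose $a\geq2$ such that $r_{an}\leq C_1^{-n}/2$ for all $n\geq1$. For each $b'\in B_{an}$ contained in $b$, one of the coordinates $z''_i$ has modulus at least $C_1^{-n}/2$ on $P_{b'}$. Division by it is a contracting homotopy of norm $O(C_1^n)$ for the Koszul complex on $P_{b'}$.
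\end{proof}

\subsection{Closed subsets of a probe, and H\"older sheaves}

\begin{proposition}\label{prop:closed}
Let $h:L\to\C^d$ be a H\"older map defined on a probe, and let $L_0$ be any closed subset of $L$. Then the restriction $\cO(h)\to\cO(h|_{L_0})$ is onto. Its kernel is a direct summand of $\cO(h)\hot\mathfrak s$, as an FN $\cO(h)$-module with connection.
\end{proposition}

\begin{proof}
Choose $k_b\in L_0$ whenever $b$ meets $L_0$. Let $\chi_n$ be the characteristic function of the union of the balls $b\in B_n$ which meet $L_0$, and let $\chi_0=1$. The spaces $\chi_nE_n$ present $\cO(h|_{L_0})$, and restriction is induced by $e_n\mapsto\chi_ne_n$. It is thus onto.

Let $\varphi=\sum e_n$ belong to the kernel $I$, and let $g_n\in E_n$ be the partial sums. By Proposition \ref{prop:presentation} for $L_0$, the sequence $\|\chi_ng_n\|$ is rapid. Since
\[
\|\chi_n\varphi\|_N\leq2^{Nn}\|\chi_ng_n\|+\sum_{m>n}2^{Nm}\|e_m\|,
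\]
the sequence $(\chi_n\varphi)_{n\geq0}$ is rapid in $\cO(h)$. This defines a map $I\to\cO(h)\hot\mathfrak s$, which is continuous by the closed graph theorem.

On the other hand, $\|\chi_n\psi\|_N\leq2^{Nn}\|\psi\|_N$ for every $\psi\in\cO(h)$. Hence
\[
(\psi_n)_{n\geq0}\longmapsto\sum_n(\chi_n-\chi_{n+1})\psi_n
\]
is a continuous map $\cO(h)\hot\mathfrak s\to I$. The composition of the two maps sends $\varphi$ to $\varphi-\lim\chi_n\varphi=\varphi$. Both maps are $\cO(h)$-linear and commute with the $\partial_i$.
\end{proof}

\begin{corollary}\label{cor:free}
The thick subcategory $\DFN(\cC(K)\hot A)$ is generated by the modules $\cC(K)\hot W$, where $W$ is an FN $A$-module. In particular, it is preserved by derived base change along H\"older maps of probes.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:closed}, with $d=0$, to the diagonal of $K\times K$. Together with Proposition \ref{prop:first}\eqref{first3}, it shows that the bimodule $\cC(K)$ lies in the thick subcategory generated by $\cC(K)\hot\cC(K)\hot\mathfrak s$. Tensoring over $\cC(K)$ with an FN module $N$, we see that $N$ lies in the thick subcategory generated by $\cC(K)\hot N\hot\mathfrak s$.
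\end{proof}

\begin{definition}\label{def:Holder}
Let $\Prb_X$ be the category whose objects are the H\"older maps $f:K\to X$, with $K$ a probe, and whose morphisms are the H\"older maps over $X$. The category of \emph{H\"older sheaves} is
\[
\DHo(X;A)=\lim_{(K,f)\in\Prb_X^{\mathrm{op}}}\DFN(\cC(K)\hot A).
\]
We write $F(f)$ for the value of a H\"older sheaf $F$ on $(K,f)$.
\end{definition}

\section{The dyadic probe of a chart}\label{sec:dyadic}

In this section, $U$ is a Stein open subset of $\C^d=\R^{2d}$.

\subsection{Construction and fibre products}
A \emph{cube of level $n\geq0$} is a product of $2d$ intervals of the form $2^{-n}[j,j+2]$, $j\in\Z$. Its \emph{children} are the $3^{2d}$ cubes of level $n+1$ which it contains. They cover it, and they overlap: after rescaling, the children of $[0,4]$ are $[0,2]$, $[1,3]$ and $[2,4]$.

Fix a locally finite family $\mathfrak Q$ of cubes in $U$ whose interiors cover $U$. For $Q\in\mathfrak Q$, let $T_Q$ be the set of sequences $Q=Q_0\supset Q_1\supset\cdots$ in which each cube is a child of the previous one. Two sequences are at distance $2^{-n}$ if they first differ at the index $n+1$. The balls of radius $2^{-n}$ correspond to the chains $(Q_0,\dots,Q_n)$, so $T_Q$ is a compact probe. We set $T=\coprod_QT_Q$, and we let $\pi:T\to U$ send a sequence to its intersection point. This map is locally Lipschitz, and it sends the ball $(Q_0,\dots,Q_n)$ onto $Q_n$.

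\begin{lemma}\label{lem:lift}
Every object of $\Prb_U$ has a morphism to $(T,\pi)$.
\end{lemma}

\begin{proof}
Let $f:K\to U$ be H\"older. After cutting $K$ into small balls, we can assume that $K$ is compact and that $f(K)$ lies in a cube $Q\in\mathfrak Q$, of level $m$ say. Choose $c$ such that $\diam f(b)\leq2^{-m-n}$ for all $n\geq1$ and $b\in K_{cn}$. Any subset of $[0,4]$ of diameter at most $1$ lies in one of the three children. Starting from $Q$, we can therefore choose inductively, for each $b\in K_{cn}$, a cube of level $m+n$ which contains $f(b)$ and is a child of the cube chosen at the previous step. This defines a lifting $K\to T_Q$ of $f$, which is H\"older with exponent $1/c$.
\end{proof}

Let $T_q=T\times_U\cdots\times_UT$ ($q+1$ factors), with the metric induced from $T^{q+1}$, and let $\pi_q:T_q\to U$ be the projection. This is the $(q+1)$-st power of $(T,\pi)$ in the category $\Prb_U$. By Proposition \ref{prop:first}\eqref{first1}, the $\cO(\pi_q)$ form a cosimplicial commutative algebra in $\sM(U)$.

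\begin{proposition}\label{prop:powers}
For each $q\geq0$, the natural morphism
\[
\cO(\pi)\otimes^L_{\cO(U)}\cdots\otimes^L_{\cO(U)}\cO(\pi)\longrightarrow\cO(\pi_q)\qquad(q+1\text{ factors})
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Define $h=(h',h''):T^{q+1}\to\C^d\times\C^{dq}$ by
\[
h'(k_0,\dots,k_q)=\pi(k_0),\qquad h''(k_0,\dots,k_q)=\bigl(\pi(k_j)-\pi(k_0)\bigr)_{1\leq j\leq q}.
\]
By Proposition \ref{prop:first}\eqref{first3} and a linear change of coordinates, the left-hand side is the Koszul complex of $z''$ on $\cO(h)$. Since $T_q=\{h''=0\}$, it suffices, by Proposition \ref{prop:Koszul}, to check \eqref{eq:Loj}.

Fix a compact piece of $T^{q+1}$, and let $n$ be larger than the levels of its $q+1$ initial cubes. Suppose that $|h''(k_0,\dots,k_q)|<2^{-n-1}$. Disjoint cubes of level $n$ are at distance at least $2^{-n}$. Hence the cubes of level $n$ which occur in the sequences $k_0,\dots,k_q$ meet pairwise. Being products of intervals, they have a common point $y$. Replace, in each $k_j$, the cubes of level $>n$ by a chain of children containing $y$. We obtain a point of $T_q$ at distance $O(2^{-n})$ from $(k_0,\dots,k_q)$. This proves \eqref{eq:Loj} with $\beta=1$.
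\end{proof}

\subsection{Averaging along the fibres}

\begin{lemma}\label{lem:average}
There exists a continuous $\cO(U)$-linear map $\mu:\cO(\pi)\to C^\infty(U)$ with $\mu(1)=1$.
\end{lemma}

\begin{proof}
Choose a smooth partition of unity $(\psi_Q)_{Q\in\mathfrak Q}$ on $U$, with $\psi_Q$ supported in the interior of $Q$. Choose also a smooth partition of unity on $\R$ by three functions, supported in $(-\infty,2]$, $[1,3]$ and $[2,\infty)$ respectively. By products, translations and dilations, we obtain for each cube $Q$ a partition of unity $(\psi_{Q,Q'})$ on $\R^{2d}$, indexed by the children $Q'$ of $Q$, such that $\psi_{Q,Q'}$ vanishes on $Q\smallsetminus Q'$. For a ball $b=(Q_0,\dots,Q_n)$, set
\[
\psi_b=\psi_{Q_0}\,\psi_{Q_0,Q_1}\cdots\psi_{Q_{n-1},Q_n}.
\]
This function is supported in $Q_n=\pi(b)$, and it is the sum of the $\psi_{b'}$ over the chains $b'$ which extend $b$ by one cube. The factor $\psi_{Q_{i-1},Q_i}$ takes values in $[0,1]$, and its derivatives of order $j$ are $O(2^{ij})$. By the Leibniz rule, the derivatives of order $j$ of $\psi_b$ are $O(2^{jn})$, with a constant depending only on $j$ and $Q_0$.

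For $x\in U$, there is thus a probability measure $\mu_x$ on $T$ such that $\mu_x(b)=\psi_b(x)$ for every ball $b$. It is supported in the compact set $\pi^{-1}(x)$. We define
\[
\mu(\varphi)(x)=\int_{\pi^{-1}(x)}\varphi_k(x)\,d\mu_x(k),
\]
where $\varphi_k(x)$ is the constant term of the formal series $\varphi_k$. This map is $\cO(U)$-linear, and $\mu(1)=1$.

On $T_Q$, write $\varphi=\sum_n\sum_b\one_bu_{n,b}$ as in Definition \ref{def:Of}. The contribution of $T_Q$ to $\mu(\varphi)$ is then $\sum_n\sum_b\psi_bu_{n,b}$. The number of balls $b$ and the derivatives of the $\psi_b$ grow at most exponentially with $n$. By Cauchy's inequalities, each derivative of $u_{n,b}$ is bounded on $\pi(b)$ by a rapid sequence. Hence this series converges in $C^\infty(U)$, to a function supported in $Q$. As $\mathfrak Q$ is locally finite, $\mu(\varphi)$ is smooth. Finally, $\varphi\mapsto\mu(\varphi)(x)$ is continuous for each $x$, so $\mu$ is continuous by the closed graph theorem.
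\end{proof}

\begin{proposition}\label{prop:descendable}
In $\sM(U)$, the unit object $\cO(U)$ belongs to the thick subcategory generated by the $\cO(\pi_q)$, $q\geq0$, and the algebra $\cO(\pi)$ is descendable.
\end{proposition}

\begin{proof}
Let $R'=J(C^\infty(U))=C^\infty(U)\lb t\rb$. This is a commutative algebra in $\sM(U)$. The map
\[
\cO(\pi)\longrightarrow R',\qquad\varphi\longmapsto\sum_\alpha\mu(\partial^\alpha\varphi)\,t^\alpha/\alpha!
\]
is the composition of the map of Lemma \ref{lem:jets}\eqref{jets1} with $J(\mu)$. It is therefore $\cD(U)$-linear, and it sends $1$ to $1$.

The $2d$ commuting operators $\partial_{\bar z_i}$ and $\partial_{z_i}-\partial_{t_i}$ are $\cD(U)$-linear endomorphisms of $R'$. Since $U$ is Stein, the Koszul complex of the $\partial_{\bar z_i}$ is a resolution of $J(\cO(U))$, by Dolbeault's theorem. By Lemma \ref{lem:jets}\eqref{jets1}, the Koszul complex of all $2d$ operators is a resolution of $\cO(U)$. Hence $\cO(U)$ is a finite iterated extension of shifts of $R'$. We conclude by Lemma \ref{lem:criterion} and Proposition \ref{prop:powers}.
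\end{proof}

\section{Proof of Theorems \ref{th:RH} and \ref{th:top}}\label{sec:proof}

\subsection{Horizontal sections along a probe}
Let $U$ be a chart and let $(K,f)\in\Prb_U$. We denote by $\sM(f;A)$ the category of $\cO(f)$-modules in $\sM(U;A)$. This is the derived category of $\cO(f)\hot A$-modules with flat connection, so it does not depend on the chart containing $f(K)$. We have two functors of extension of scalars
\begin{equation}\label{eq:roof}
\sM(U;A)\xrightarrow{\ \Psi_f\ }\sM(f;A)\xleftarrow{\ \Phi_f\ }\sD(\cC(K)\hot A),
\end{equation}
namely $\Psi_f=\cO(f)\otimes^L_{\cO(U)}(\cdot)$ and $\Phi_f=\cO(f)\otimes^L_{\cC(K)}(\cdot)$. They come from the diagram $\cO(U)\to\cO(f)\leftarrow\cC(K)$, which involves no choice of coordinates and is strictly functorial in $(U,K,f)$. Hence \eqref{eq:roof} is natural in $(U,K,f)$ and commutes with extension of scalars in $A$. For $A=\C$, both functors are symmetric monoidal.

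The right adjoint of $\Phi_f$ is the de Rham functor $\DR$, that is, the Koszul complex of $\partial_1,\dots,\partial_d$ placed in degrees $0,\dots,d$. The next statement takes the place of Cauchy's existence theorem.

\begin{proposition}\label{prop:Cauchy}\mbox{}
\begin{enumerate}
\item\label{Cauchy1}
The functor $\Phi_f$ is fully faithful.
\item\label{Cauchy2}
For $M\in\DFN(\cD(U)\hot A)$, we have $\Psi_fM\simeq\Phi_fN$ for some $N\in\DFN(\cC(K)\hot A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{Cauchy1} By Proposition \ref{prop:Poincare} and the exactness of $\hot$, the unit $N\to\DR\Phi_fN$ is an isomorphism for $N=\cC(K)\hot W$, where $W$ is an FN $A$-module. These objects generate $\sD(\cC(K)\hot A)$ under shifts and colimits, and both functors commute with colimits. Hence the unit is always an isomorphism.

\eqref{Cauchy2} By \eqref{Cauchy1}, the essential image $\mathsf I$ of $\DFN(\cC(K)\hot A)$ is a thick subcategory. It contains $\cO(f)\hot W$ for each FN $A$-module $W$, the connection acting on the first factor. By Lemma \ref{lem:jets}\eqref{jets2}, we can assume that $M=\cP(U)\hot W$. Then
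\[
\Psi_fM=\cO(f)\hot\C\lb t\rb\hot W,
\]
with the connection $\partial_z-\partial_t$.

Let $\delta=(f,f):K\to U\times U$. In the coordinates $(z,t)$, with $t=w-z$, this map is the product of $f$ and of the map from a point to $0\in\C^d$. By Proposition \ref{prop:first}\eqref{first2} and \eqref{first3}, we get $\Psi_fM\simeq\cO(\delta)\hot W$, where $\cO(f)$ and the connection act through the first factor of $U\times U$.

Now $\delta$ is the restriction of $f\times f$ to the diagonal of $K\times K$. Proposition \ref{prop:closed} thus gives an exact sequence
\[
0\to I\hot W\to\cO(f)\hot\bigl(\cO(f)\hot W\bigr)\to\cO(\delta)\hot W\to0,
\]
in which the first term is a direct summand of $\cO(f)\hot(\cO(f)\hot\mathfrak s\hot W)$. In these tensor products, the module structure and the connection only involve the leftmost factor. The first two terms therefore belong to $\mathsf I$, and so does the third.
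\end{proof}

\subsection{Proof of Theorem \ref{th:RH}}

\subsubsection*{Step 1: Descent on a chart}
Let $U$ be a chart, and let $(T,\pi)$ be its dyadic probe in some coordinates. For $(K,f)\in\Prb_U$, the simplicial set
\[
[q]\longmapsto\Hom_{\Prb_U}(K,T_q)=\Hom_{\Prb_U}(K,T)^{q+1}
\]
is contractible, since $\Hom_{\Prb_U}(K,T)$ is not empty (Lemma \ref{lem:lift}). By the cofinality criterion \cite[Th.\,4.1.3.1]{HTT}, limits indexed by $\Prb_U^{\mathrm{op}}$ can be computed on the simplicial object $T_\bullet$. Propositions \ref{prop:powers} and \ref{prop:descendable}, together with \eqref{eq:Mathew}, then show that the functors $\Psi_f$ induce an equivalence
\begin{equation}\label{eq:descent}
\sM(U;A)\overset\sim\longrightarrow\lim_{f\in\Prb_U^{\mathrm{op}}}\sM(f;A)
\end{equation}
when $A=\C$. The general case follows by taking $A$-modules on both sides.

\subsubsection*{Step 2: The equivalence on a chart}
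By Proposition \ref{prop:Cauchy}\eqref{Cauchy1} and \eqref{eq:descent}, the functors $\Phi_f$ induce a fully faithful functor
\[
\DHo(U;A)\longrightarrow\sM(U;A).
\]
Its essential image consists of the objects $M$ such that, for each $f$, the object $\Psi_fM$ comes from $\DFN(\cC(K)\hot A)$. By Proposition \ref{prop:Cauchy}\eqref{Cauchy2}, this image contains $\DFN(\cD(U)\hot A)$.

Conversely, let $M$ be in the image. By Corollary \ref{cor:free}, $\cO(\pi_q)\otimes^L_{\cO(U)}M$ lies in the thick subcategory generated by the modules $\cO(\pi_q)\hot W$, which are FN modules over $\cD(U)\hot A$. By Proposition \ref{prop:descendable}, $M$ lies in the thick subcategory generated by the $\cO(\pi_q)\otimes^L_{\cO(U)}M$. Hence $M\in\DFN(\cD(U)\hot A)$.

This proves the theorem for $U$. An object $M$ and the corresponding H\"older sheaf $F=\DR^\rH M$ are related by
\begin{equation}\label{eq:DRH}
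F(f)=\DR\bigl(\cO(f)\otimes^L_{\cO(U)}M\bigr),\qquad
M=\lim_{[q]\in\Delta}\cO(\pi_q)\otimes^L_{\cC(T_q)}F(\pi_q).
\end{equation}

\subsubsection*{Step 3: Gluing}
The equivalence of Step 2 is defined by \eqref{eq:roof} alone. It is therefore natural in $U$, and symmetric monoidal if $A=\C$. Passing to the limit over the charts, we get
\[
\DFN(\cD_X;A)\simeq\lim_U\DHo(U;A).
\]
For $(K,f)\in\Prb_X$, the ordered set of charts containing $f(K)$ is stable under intersection, so it is empty or contractible. The right-hand side is thus the limit of the categories $\DFN(\cC(K)\hot A)$ over the sieve of those $(K,f)$ whose image lies in some chart.

The functor $K\mapsto\DFN(\cC(K)\hot A)$ takes finite disjoint unions to products. In other words, it is a sheaf on $\Prb_X$ for the topology given by finite partitions into open subsets. Since $X$ is a finite union of charts, every object of $\Prb_X$ has such a partition whose members map into charts: cut each compact piece into small balls, and sort these balls according to the charts. Our sieve is therefore a covering sieve, and the limit over it is $\DHo(X;A)$. All these constructions commute with restriction to open subsets of $X$.\qed

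\subsection{Proof of Theorem \ref{th:top}}
A locally bi-H\"older homeomorphism $g:X\to Y$ induces an isomorphism of categories $\Prb_X\to\Prb_Y$, $(K,f)\mapsto(K,g\circ f)$, which does not change the algebras $\cC(K)$. Hence $\DHo(X;A)\simeq\DHo(Y;A)$, and the first assertion follows from Theorem \ref{th:RH}. By Sullivan's theorem \cite{Su} (see also \cite{TV}), two homeomorphic Lipschitz manifolds without boundary, of real dimension different from $4$, are related by a locally bi-Lipschitz homeomorphism. This gives the second assertion.\qed

\section{The relative solution functor and proof of Theorem \ref{th:rel}}\label{sec:rel}

\subsection{Relative H\"older sheaves}
Let $S$ be a complex manifold. For charts $V'\subset V$ of $S$, the functor $\cO(V')\otimes^L_{\cO(V)}(\cdot)$ is computed on FN modules by a finite Koszul complex, by \eqref{eq:Koszul}. It thus preserves the categories $\DFN$. We obtain a presheaf of stable $\infty$-categories
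\[
U\times V\longmapsto\DHo(U;\cO(V))\qquad(U\text{ open in }X,\ V\text{ a chart of }S)
\]
on a basis of open subsets of $X\times S$.

\begin{definition}
We denote by $\sD_\rH(X\times S/S)$ the category of global sections of the associated sheaf of $\infty$-categories. For two objects $F,G$, we denote by $\Rhom(F,G)$ their sheaf of morphisms. It is a complex of $p^{-1}\cO_S$-modules on $X\times S$.
\end{definition}

For local sections of the presheaf, $\Rhom$ is the sheaf associated with the presheaf of complexes $\RHom$. Since \eqref{eq:roof} commutes with extension of scalars in $A$, Theorem \ref{th:RH} identifies our presheaf with $U\times V\mapsto\DFN(\cD_U;\cO(V))$. For charts $U$ and $V$, we set
\[
\cC_S|_{U\times V}=\DR^\rH\bigl(\cO(U\times V)\bigr),\qquad
\cO^\rH_{X\times S}|_{U\times V}=\DR^\rH\bigl(\cP(U)\hot\cO(V)\bigr).
\]
These formulas define global objects. The $w$-action on $\cP(U)$ makes the ring $\cD(U\times V/V)$ of relative differential operators of finite order act on the second one. By \eqref{eq:DRH}, Proposition \ref{prop:Poincare} and Lemma \ref{lem:jets}\eqref{jets1}, their values on $f:K\to U$ are
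\begin{equation}\label{eq:values}
\cC_S(f)=\cC(K)\hot\cO(V),\qquad\cO^\rH_{X\times S}(f)=\cO(f)\hot\cO(V),
\end{equation}
with the natural action of differential operators on the latter.

\begin{proposition}\label{prop:End}
The action above induces an isomorphism
\[
\DXS\overset\sim\longrightarrow\Rhom(\cO^\rH_{X\times S},\cO^\rH_{X\times S}).
\]
Moreover, $\Rhom(\cC_S,\cO^\rH_{X\times S})\simeq\cO_{X\times S}$ as a $\DXS$-module.
\end{proposition}

\begin{proof}
Let $U$ and $V$ be connected charts, and set $E=\cO(U\times V)$. Then $\cP(U)\hot\cO(V)$ is isomorphic to $J(E)$, and its underlying $E$-module is $E\hot\C\lb t\rb$. By Theorem \ref{th:RH} and Lemma \ref{lem:jets}\eqref{jets3}, we have in $\DHo(U;\cO(V))$
\begin{align*}
\RHom(\cC_S,\cO^\rH_{X\times S})&\simeq\RHom_E(E,E)\simeq\RHom_\sV(\C,E)=E,\\
\RHom(\cO^\rH_{X\times S},\cO^\rH_{X\times S})&\simeq\RHom_E(E\hot\C\lb t\rb,E)\simeq\RHom_\sV(\C\lb t\rb,E).
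\end{align*}
In the first line, $a\in E$ corresponds to the horizontal section $a(w,s)$, on which the $w$-action is the usual one. This proves the second assertion.

In the second line, the operator $\sum a_\alpha\partial^\alpha$ corresponds to the map $t^\alpha\mapsto\alpha!\,a_\alpha$. Since $E$ has a continuous norm, every continuous linear map $\C\lb t\rb\to E$ vanishes on a power of the maximal ideal. Hence the cohomology in degree zero is $\cD(U\times V/V)$.

It remains to show that a class $\xi\in\Ext^i_\sV(\C\lb t\rb,E)$, $i\geq1$, vanishes locally on $U\times V$. By \ref{subsec:FN}\eqref{Vb}, it is killed by a closed embedding of $E$ into an FN space $E'$. Let $\Omega=\{|y|<r\}$ be a coordinate polydisc whose closure lies in $U\times V$. The restriction $E\to\cO(\Omega)$ can be written
\[
a\longmapsto\sum_\gamma\lambda_\gamma(a)(y/r)^\gamma,\qquad
|\lambda_\gamma(a)|\leq\sup_\Omega|a|.
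\]
By the Hahn-Banach theorem, the $\lambda_\gamma$ extend to linear forms on $E'$ which are all bounded by one continuous seminorm. The same series then defines a continuous map $E'\to\cO(\Omega)$ which extends the restriction. Therefore the restriction of $\xi$ to $\Omega$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{th:rel}}
Let $L^\bullet$ be a bounded complex of free modules of finite rank over $\cD(U\times V/V)$. We set
\[
\Sol^\rH L^\bullet=\DR^\rH\Hom_{\cD(U\times V/V)}\bigl(L^\bullet,\cP(U)\hot\cO(V)\bigr),
\]
where $\Hom$ is taken for the $w$-action. The complex $\Hom$ is a bounded complex of FN modules for the $z$-action, and it depends in a strictly functorial way on $L^\bullet$, $U$ and $V$. We thus obtain a morphism of presheaves of $\infty$-categories, contravariant in $L^\bullet$.

The sheaf associated with the source consists of the complexes of $\DXS$-modules which are locally quasi-isomorphic to bounded complexes of free modules of finite rank. Its global sections contain $\Db_{\mathrm{coh}}(\DXS)$, because a coherent module locally has a finite free resolution (lift such a resolution of the graded module of a good filtration). This defines $\Sol^\rH$.

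The functor is exact, and it sends $\DXS$ to $\cO^\rH_{X\times S}$. Consider the natural morphisms
\begin{align*}
\Rhom_{\DXS}(\cM,\cN)&\longrightarrow\Rhom(\Sol^\rH\cN,\Sol^\rH\cM),\\
\Rhom(\cC_S,\Sol^\rH\cM)&\longrightarrow\Rhom_{\DXS}\bigl(\cM,\Rhom(\cC_S,\cO^\rH_{X\times S})\bigr).
\end{align*}
To show that they are isomorphisms, we can work locally, and free resolutions reduce us to $\cM=\cN=\DXS$. The second morphism is then the identity, and the first one is an isomorphism by Proposition \ref{prop:End}.

Taking global sections in the first isomorphism gives full faithfulness. Taking $\cM=\DXS$ in it gives $\cN\simeq\Rhom(\Sol^\rH\cN,\cO^\rH_{X\times S})$. The second isomorphism, together with Proposition \ref{prop:End}, gives the last formula of the theorem.\qed

\subsection{Two examples}
By \eqref{eq:values}, the value of $\Sol^\rH\cM$ on a probe with small image is the complex of solutions of $\cM$ in $\cO(f)\hot\cO(V)$. On a point $x$, it is the complex of formal solutions along $\{x\}\times V$, whose comparison with holomorphic solutions enters the regularity criterion of \cite[\S4]{FMS}.

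\begin{example}[A regular module]
Let $Z=\{z''=0\}\subset\C^{d'}\times\C^{d''}$, let $S$ be a point, and let $\cM$ be the quotient of $\cD_X$ by the left ideal generated by the $z''_i$ and the $\partial_{z'_j}$. Its usual solution complex is $\C_Z[-d'']$. If $f:K\to X$ satisfies \eqref{eq:Loj}, then Propositions \ref{prop:Koszul} and \ref{prop:Poincare} give
\[
(\Sol^\rH\cM)(f)\simeq\cC(f^{-1}Z)[-d''].
\]
\end{example}

\begin{example}[A degenerating irregular singularity]
Let $\cM$ be defined by $z^2\partial_z+s$, as in the introduction. Fix $\theta\in\R$, and let $K$ consist of $x_\infty=0$ and of the points $x_j=2^{-j}e^{i\theta}$, $j\geq1$. We give it the ultrametric $\dist(x_j,x_k)=2^{-\min(j,k)}$ for $j\neq k$, and we let $f:K\to\C$ be the inclusion.

The equation has no nonzero solution in $\cO(V)\lb z\rb$. A solution in $\cO(f)\hot\cO(V)$ therefore vanishes at $x_\infty$, and it has the form $c_j(s)e^{s/z}$ at $x_j$. By the proof of Proposition \ref{prop:closed}, its constant terms form a rapid sequence. Conversely, this condition is sufficient, because $e^{s/z-s/x_j}$ is bounded on the discs $|z-x_j|<8^{-j}$, locally uniformly in $s$. Hence the space of solutions is
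\[
\bigl\{(c_j)_{j\geq1}\ :\ c_j\in\cO(V)\text{ and }(c_j\,e^{s/x_j})_{j\geq1}\text{ is rapid in }\cO(V)\bigr\}.
\]
In this way the H\"older sheaf records the exponential growth of the solutions in every direction, by a formula which remains valid across $s=0$.
\end{example}

\end{document}
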